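# The Vlasov limit of the two-dimensional electron gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Vlasov equation from the Schrödinger dynamics of $N$ fermions on the two-dimensional torus with the unregularized Coulomb repulsion $1/|x|$. The force has the size of the critical Hardy weight $|x|^{-2}$ and is not locally integrable. The limit holds at zero and at positive temperature, with an algebraic rate, for as long as the Vlasov solution stays regular. The proof adapts Schulz's division of the critical fermionic Hardy inequality into squares of high and low occupation. At high occupation, Neumann bracketing shows that a modulated free energy controls density fluctuations in $L^2$. At low occupation the force need not be small, but its time average is.

## 1. The planar electron gas

Let $N\ge2$ spinless fermions move on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. Put $\hbar=(2\pi)^{-1}N^{-1/2}$ and $\hat p=-\mathrm i\hbar\nabla$. For $\lambda>0$ define, on antisymmetric functions,
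$$
H=K+W,\qquad K=\frac12\sum_i\hat p_i^2,\qquad W=\frac1N\sum_{i<j}V(x_i-x_j),\qquad V(x)=\sum_{0\ne k\in2\pi\mathbb Z^2}\frac{2\pi\lambda}{|k|}e^{\mathrm ik\cdot x}.
$$
Thus $V(x)=\lambda/|x|+O(1)$. Since $N\hbar^2$ is constant, $\hbar^{-2}H$ describes $N$ electrons of fixed charge in a fixed cell with a neutralizing background.

A density matrix evolves by $\Gamma_t=e^{-\mathrm itH/\hbar}\Gamma_0e^{\mathrm itH/\hbar}$, and we write $\langle A\rangle_t=\operatorname{Tr}A\Gamma_t$. The problem is to show that, as $N\to\infty$, this evolution is governed by
$$
\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,\qquad U=V*\rho,\qquad \rho=\int f\,dv. \tag{1.1}
$$

For smooth potentials the Vlasov limit is due to Narnhofer and Sewell [NS] and Spohn [Sp]. Benedikter, Porta and Schlein [BPS] obtained the finer Hartree–Fock approximation. For $|x|^{-a}$ in three dimensions, Chong, Lafleche and Saffirio [CLS] reach times of order one when $a<1/2$. For $1/2\le a\le1$ they need a cutoff or a vanishing time interval. The Coulomb result of [PRSS] assumes bounds on the Hartree–Fock solution.

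For classical particles, duality methods cover locally square-integrable forces [BDJ]. They have recently reached the planar logarithmic potential and the sub-Coulomb potentials in three dimensions [NN].

In all these works the force is locally integrable. Stronger singularities have been treated for monokinetic data [Se], which the Pauli principle excludes here; see the survey [R]. To our knowledge the problem was open for the planar electron gas. Its force is one full power more singular than that of the planar Vlasov–Poisson system.

**Regular solutions.** Fix a temperature $\theta\ge0$. Let $F(y)=(1+e^{y/\theta})^{-1}$, with $F=\mathbf 1_{(-\infty,0)}$ if $\theta=0$. Let $C_b^\infty$ denote the functions on $\mathbb T^2\times\mathbb R^2$ that are bounded together with all derivatives. A solution of (1.1) of mass one is *regular* on $[0,T]$ if:

- $\rho$ is smooth on $[0,T]\times\mathbb T^2$;
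- $f_t=F(h_t)$, where $h$ is constant along characteristics and $h_0-\frac12|v|^2\in C_b^\infty$;
- in the case $\theta=0$, $\nabla_vh_t\neq0$ on the Fermi surface $\{h_t=0\}$.

Write $h_t=\frac12|v|^2+U_t+\psi_t$. Then
$$
\partial_t\psi+v\cdot\nabla_x\psi=\nabla U\cdot\nabla_v\psi-\partial_tU. \tag{1.2}
$$
Integration along characteristics shows that $\psi_t$ is bounded in $C_b^\infty$.

For $b=\sum_{m\in2\pi\mathbb Z^2}e^{\mathrm im\cdot x}b_m(v)$, the Weyl quantization and its empirical mean are
$$
\operatorname{Op}(b)=\sum_me^{\mathrm im\cdot x}b_m(\hat p+\hbar m/2),\qquad \mathsf m(b)=\frac1N\sum_i\operatorname{Op}(b)_i .
$$
Let $S$ be the von Neumann entropy and $\mathsf s(y)=-y\log y-(1-y)\log(1-y)$. Define
$$
\begin{aligned}
\mathcal F[f]&=\iint\Big(\tfrac12|v|^2f-\theta\,\mathsf s(f)\Big)+\frac12\int U\rho,\\
\mathcal E(t)&=\frac{\langle H\rangle_t-\theta S(\Gamma_t)}N-\mathcal F[f_t]+\langle\mathsf m(\psi_t)\rangle_t-\iint\psi_tf_t .
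\end{aligned}
$$

**Theorem 1.1.** *There is an absolute constant $\varepsilon>0$ with the following property. Let $f$ be regular on $[0,T]$. Let $\Gamma_0$ have finite kinetic energy and satisfy $\mathcal E(0)\le1$. Then for every real $b\in C_c^\infty(\mathbb T^2\times\mathbb R^2)$ and all $t\in[0,T]$,*
$$
|\mathcal E(t)|+\Big\langle\Big(\mathsf m(b)-\iint bf_t\Big)^2\Big\rangle_t\le C\big(\mathcal E(0)_++N^{-\varepsilon}\big), \tag{1.3}
$$
*with $C$ independent of $N$ and $\Gamma_0$.*

*Moreover, $\mathcal E(0)\le CN^{-\varepsilon}$ if $\Gamma_0$ is the Gibbs state of $H+\sum_i\operatorname{Op}(\psi_0)_i$ at temperature $\theta$, or a ground state when $\theta=0$.*

**Remark 1.2.** We have $\mathcal E(0)\to0$ whenever the initial Wigner functions converge weakly to $f_0$ and the free energy per particle converges to $\mathcal F[f_0]$. No quasi-free structure is required. If $\psi_0$ depends only on $x$, the theorem describes the exact equilibrium state in the external potential $\psi_0$ after that potential is switched off.

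**Remark 1.3.** The operator $\nabla V*$ has order zero. The usual Sobolev energy method for transport equations therefore gives regular solutions for a short time. For $\theta>0$ one applies it to $f$. For $\theta=0$ and a star-shaped Fermi sea $\{|v|<r(t,x,e)\}$, where $e=v/|v|$, one applies it to
$$
\partial_tr+r\,e\cdot\nabla_xr-r^{-1}\nabla U\cdot\nabla_er=-e\cdot\nabla U,\qquad \rho=\tfrac12\int_{\mathbb S^1} r^2\,de .
$$
We make no claim beyond the time of regularity.

**Structure of the paper.** Section 2 explains the strategy. Section 3 reduces the theorem to a coercivity estimate and a force estimate. Section 4 proves them, treating low and high occupancies separately. The appendices contain two technical lemmas and the construction of initial states.

## 2. Strategy

The functional $\mathcal E$ combines the relative entropy of Yau [Y, NY] with a modulated energy, as in [BJW]. Formally its derivative is $-\int\delta j\cdot\nabla V*\delta\rho$, where $\delta\rho$ and $\delta j$ are fluctuations of the density and of a current. This is bounded by their $L^2$ norms. In two dimensions the Pauli principle makes the kinetic energy quadratic in the density, so $\mathcal E$ should control these norms.

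Schulz [S] exploited the same balance to find the sharp constant in the critical fermionic Hardy inequality, which was obtained independently in [V]. He expresses $|x|^{-2}$ through occupation numbers of dyadic squares, following [FdL]. On highly occupied squares he uses Neumann eigenvalue sums, which lose nothing to leading order. Squares with few particles get a separate argument.

We follow this division, although we do not need his logarithmic weights. At high occupation we also record the momenta inside each square. At low occupation a new ingredient is needed, because the force exerted by nearby particles can be of order one. Proposition 4.3 shows that its effect averages out in time, for every state of bounded energy per particle.

## 3. Proof of the main theorem

Constants $C,c>0$ may depend on $\lambda,\theta,T,f$ and on fixed symbols, and $N$ is large. Fix a radial $\chi\in C_c^\infty(\mathbb R^2)$ with $0\le\chi\le1$, equal to $1$ for $|v|\le1$ and to $0$ for $|v|\ge2$. Let $V_r$ have the Fourier coefficients $\chi(rk)\hat V(k)$. On the torus, $|x|$ is the distance to $0$.

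**Lemma 3.1 (Dyadic bounds).** *For $0<r\le1$,*
$$
|\partial^\alpha V_r(x)|\le C_\alpha(r+|x|)^{-1-|\alpha|},\qquad |V-V_r|\le u_r:=\frac{C}{|x|(1+|x|/r)^{3}}, \tag{3.1}
$$
*and, on antisymmetric functions,*
$$
\sum_{i\ne j}u_r(x_i-x_j)\le CrNK. \tag{3.2}
$$

The proof is in Appendix A. It follows that $\pm W\le\frac14K+CN$, so $H$ is defined as a form on $H^1$. Commutators with $H$ are understood as forms. They will only involve bounded operators that preserve $H^1$, as do their adjoints.

We will use the elementary inequality
$$
\mathsf s(y)\le ay+e^{-a}\qquad(0\le y\le1,\ a\in\mathbb R). \tag{3.3}
$$
For $\theta>0$, apply it to the plane-wave occupations with $a=|p|^2/8\theta$. Subadditivity of entropy gives $\theta S\le\frac14\langle K\rangle+CN$. Hence $\mathcal E(0)\le1$ and conservation of energy imply
$$
\langle K\rangle_t\le CN\qquad(t\in\mathbb R). \tag{3.4}
$$

The Pauli principle gives $\|\sum_iA_i\|\le\|A\|_1$ for trace-class $A$. Freezing $x_j$, we obtain for any family $A(y)$
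$$
\Big\|\sum_{i:\,i\ne j}A(x_j)_i\Big\|\le\sup_y\|A(y)\|_1 \tag{3.5}
$$
on functions antisymmetric in the variables other than $x_j$.

**Truncation.** Set $P=N^\varepsilon$ and $M=P^{16}$. The small absolute constant $\varepsilon$ is fixed in Section 4.1; in particular $M\hbar\le1/P$. For $b\in C_b^\infty$ let
$$
b^P=\chi(v/P)\sum_{|m|\le P}e^{\mathrm im\cdot x}b_m(v).
$$
These symbols are bounded in $C_b^\infty$ uniformly in $P$. The Fourier coefficients of $b-b^P$ are at most $CP^{-1}(1+|m|)^{-4}(1+|v|)$. By (3.4),
$$
|\langle\mathsf m(b-b^P)\rangle_t|\le C/P. \tag{3.6}
$$

**Squares.** Tile $\mathbb T^2$ by dyadic squares $Q$ with centres $x_Q$ and side $\ell\in[P^8\hbar,2P^8\hbar)$. Their mean occupation is $\nu=N\ell^2\asymp M$. The functions
$$
e_{Q,p}=\ell^{-1}\mathbf 1_Q\,e^{\mathrm ip\cdot x/\hbar},\qquad p\in\nu^{-1/2}\mathbb Z^2,
$$
form an orthonormal basis. Their occupation numbers $n_{Q,p}\in\{0,1\}$ commute, and $n_Q=\sum_pn_{Q,p}$ counts the particles in $Q$. For $x\in Q$ define
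$$
D_Q(b)=\sum_pb(x_Q,p)|e_{Q,p}\rangle\langle e_{Q,p}|,\qquad \hat\rho_b(x)=\frac1\nu\sum_pb(x_Q,p)n_{Q,p},\qquad \rho_b=\int bf_t\,dv .
$$
Let $k_Q=\hbar\sqrt{-\Delta_Q}$, with Neumann boundary conditions.

**Lemma 3.2.** *Let $b$ have $x$-frequencies $|m|\le P$ and support in $|v|\le2P$, with $\|b\|_{C^{10}}\le1$. Then*
$$
\|\mathbf 1_Q\operatorname{Op}(b)-D_Q(b)\|_1\le C\nu P^{-2},\qquad\|\mathbf 1_Q\operatorname{Op}(b)\|_1\le C\nu P^2 .
$$
*If $b$ depends only on $|v|$, then also $\|b(k_Q)-D_Q(b)\|_1\le C\nu P^{-4}$.*

The proof is in Appendix B. Summing over the $N/\nu$ squares gives, for $b\in C_b^\infty$,
$$
\Big\|\mathsf m(b^P)-\int\hat\rho_{b^P}\Big\|\le CP^{-2}. \tag{3.7}
$$

Put $\hat\rho=\hat\rho_1$, $\hat\jmath=\hat\rho_{\nabla_v\psi_t^P}$ and $\Phi=\operatorname{Op}(\psi_t^P)$. For a potential $V'$ define
$$
\mathcal G[V']=\frac{\mathrm i}{N^2\hbar}\sum_{i\ne j}\,[V'(x_i-x_j),\Phi_i].
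$$

**Proposition 3.3 (Coercivity).** *Uniformly for real $b$ with $|b|+|\nabla b|\le1$ and for $t\in[0,T]$,*
$$
\big\langle\|\hat\rho_b-\rho_b\|_{L^2}^2\big\rangle_t\le C\big(\mathcal E(t)+C_1/P\big).
$$
*In particular $\mathcal E(t)\ge-C_1/P$.*

**Proposition 3.4 (Force).** *For $t\in[0,T]$,*
$$
\Big|\int_0^t\Big\langle\mathcal G[V]+\int\hat\jmath\cdot\nabla V_{M\hbar}*\hat\rho\Big\rangle_{t'}dt'\Big|\le C/P .
$$

Both are proved in Section 4. We first deduce the theorem.

*Proof of Theorem 1.1.* The quantities $\langle H\rangle_t$, $S(\Gamma_t)$ and $\mathcal F[f_t]$ are conserved. By (1.2),
$$
\frac d{dt}\iint\psi f=-\int\partial_tU\,\rho .
$$
The identity $\frac{\mathrm i}\hbar[\frac12\hat p^2,\operatorname{Op}(b)]=\operatorname{Op}(v\cdot\nabla_xb)$ is exact, and truncation commutes with $\partial_t+v\cdot\nabla_x$. Hence
$$
\frac d{dt}\langle\mathsf m(\psi^P)\rangle_t=\big\langle\mathsf m\big((\nabla U\cdot\nabla_v\psi-\partial_tU)^P\big)\big\rangle_t+\langle\mathcal G[V]\rangle_t .
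$$
We have $(\nabla U\cdot\nabla_v\psi)^P=\nabla U\cdot\nabla_v\psi^P+O(1/P)$ uniformly. Apply (3.7) to this symbol and (3.6) to $\partial_tU$. The first term on the right then equals $\langle\int(\nabla U\cdot\hat\jmath-\partial_tU\,\hat\rho)\rangle_t+O(1/P)$. With (3.6) and Proposition 3.4,
$$
\mathcal E(t)=\mathcal E(0)+\int_0^t\langle\mathcal D\rangle_{t'}\,dt'+O(1/P),
$$
where
$$
\mathcal D=\int\hat\jmath\cdot(\nabla U-\nabla V_{M\hbar}*\hat\rho)-\int\partial_tU\,(\hat\rho-\rho).
$$

Let $j=\int\nabla_v\psi\,f\,dv$. Since $\int\nabla_vh\,F(h)\,dv=0$, we have $j=-\int vf\,dv$, and so $\operatorname{div}j=\partial_t\rho$. By (3.1) and the smoothness of $\rho$,
$$
\nabla U=\nabla V_{M\hbar}*\rho+O(M\hbar),\qquad \partial_tU=V_{M\hbar}*\operatorname{div}j+O(M\hbar)
$$
uniformly. As $\hat\rho$ and $\hat\jmath$ are bounded in $L^1$, this gives
$$
\mathcal D=-\int(\hat\jmath-j)\cdot\nabla V_{M\hbar}*(\hat\rho-\rho)+O(1/P).
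$$
The multiplier $k\hat V_{M\hbar}(k)$ is bounded by $2\pi\lambda$, and $\rho_{\nabla_v\psi^P}=j+O(1/P)$. Plancherel's theorem and Proposition 3.3 yield
$$
\mathcal E(t)\le\mathcal E(0)+C/P+C\int_0^t(\mathcal E(t')+C_1/P)\,dt'.
$$
Grönwall's lemma bounds $|\mathcal E(t)|$ as claimed.

For $b\in C_c^\infty$ we have $\|\mathsf m(b-b^P)\|\le C/P$. Thus (3.7) and Proposition 3.3 bound the second term in (1.3). The statement on Gibbs states is proved in Appendix C. ∎

## 4. High and low occupation regimes

We split the interaction at the length $M\hbar$. It is a small power of $N$ times the mean distance between particles.

**Lemma 4.1 (Low occupancies).** *For $t\in[0,T]$,*
$$
\Big|\int_0^t\langle\mathcal G[V-V_{M\hbar}]\rangle_{t'}\,dt'\Big|\le C/P.
$$

**Lemma 4.2 (High occupancies).** *At every time in $[0,T]$,*
$$
\Big\|\mathcal G[V_{M\hbar}]+\int\hat\jmath\cdot\nabla V_{M\hbar}*\hat\rho\,\Big\|\le C/P.
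$$

*Proof of Proposition 3.4.* Integrate Lemma 4.2 in time and add Lemma 4.1. ∎

### 4.1 Low occupancies

We state an averaging estimate, deduce Lemma 4.1 from it, and then prove it. We regard $\Psi=\Gamma_t^{1/2}$ as a unit vector in the Hilbert–Schmidt class, so that $\langle A\rangle_t=\langle\Psi,A\Psi\rangle$.

Let $a(g)$ be the fermionic annihilation operators, with $\|a(g)\|=\|g\|_2$. For $p\in N^{-1/2}\mathbb Z^2$ put $e_p=e^{\mathrm ip\cdot x/\hbar}$ and $a_p=a(e_p)$. For $\mu$ in the same lattice and $J\in C_c^\infty(\mathbb R^8)$ let
$$
B_\mu[J]=\frac1{N^2}\sum_{p_1+p_2=p_3+p_4+\mu}J(p_1,\dots,p_4)\,a_{p_1}^*a_{p_2}^*a_{p_4}a_{p_3}.
$$
If $J=\gamma_1\otimes\gamma_2\otimes\bar\gamma_3\otimes\bar\gamma_4$, then
$$
B_\mu[J]=\int_{\mathbb T^2}e^{\mathrm i\mu\cdot z/\hbar}a^*(g_{1z})a^*(g_{2z})a(g_{4z})a(g_{3z})\,dz,\qquad g_{jz}=N^{-1/2}\sum_p\gamma_j(p)e^{-\mathrm ip\cdot z/\hbar}e_p . \tag{4.1}
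$$
Let $\|J\|_A$ be the $L^1$ norm of the Fourier transform, normalized to be submultiplicative. Suppose $J$ is supported in $\max_j|p_j|\le2R$, with $R\ge1$. Fourier inversion writes $J$ as a superposition of products of modulated copies of $\chi(\cdot/2R)$. Therefore
$$
\|B_\mu[J]\|\le CR^4\|J\|_A. \tag{4.2}
$$

**Proposition 4.3 (Averaging).** *Let $0<\eta\le1\le R$. Let $\gamma_1,\dots,\gamma_4$ be supported in $|p|\le R$, with $\|\gamma_j\|_{C^4}\le1$. Assume that the support of $\gamma_1$, or that of $\gamma_3$, has distance at least $\eta$ from the other three supports. Then the operator $B$ in (4.1) satisfies*
$$
\Big|\int_0^t\langle B\rangle_{t'}\,dt'\Big|\le C(R/\eta)^{A_0}\,\hbar^{1/24}\qquad(0\le t\le T),
$$
*where $A_0$ is an absolute constant.*

*Proof of Lemma 4.1.* Below, $P^{O(1)}$ means $CP^A$ with an absolute exponent $A$.

**Very close pairs.** Let $r=\hbar/M$. The operator $\Phi$ is bounded and its range lies in $|\hat p|\le3P$. Hence $\operatorname{Tr}\Phi\, u_r(\cdot-y)\Phi\le CNP^2r$. By Cauchy–Schwarz, (3.2), (3.4) and (3.5),
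$$
|\langle\mathcal G[V-V_r]\rangle|\le\frac2{N^2\hbar}\Big\langle\sum_{i\ne j}u_r(x_i-x_j)\Big\rangle^{1/2}\Big\langle\sum_{i\ne j}\Phi_iu_r(x_i-x_j)\Phi_i\Big\rangle^{1/2}\le\frac{CP}M .
$$
It remains to treat $V'=V_{\hbar/M}-V_{M\hbar}$. Its Fourier coefficients are $\hbar w(\hbar k)$, where
$$
w(q)=2\pi\lambda|q|^{-1}\big(\chi(q/M)-\chi(Mq)\big).
$$
This function is smooth, even, and supported in $1/M\le|q|\le2M$.

**Momentum cutoff.** By (3.1), $|V'|\le C\min(M/\hbar,u_{M\hbar})$. Thus $\sum_Q\ell^2\sup_Q|V'(\cdot-y)|\le CM^2\hbar$, and Lemma 3.2 gives
$$
\hbar^{-1}\|[V'(\cdot-y),\Phi]\|_1\le CNP^2M^2 .
$$
Put $R=P^3M^2$. Multiply the $(i,j)$ term of $\mathcal G[V']$ on both sides by $\chi(\hat p_j/R)$. By (3.4), $\|(1-\chi(\hat p_j/R))\Psi\|\le C/R$. By (3.5), the expectation therefore changes by $O(1/P)$. The same cutoff on particle $i$ changes nothing, since its momenta in this term are at most $4P+2M$.

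The resulting operator is $\sum_{|m|\le P}B_{\hbar m}[J_m']$. With $\mu=\hbar m$, $\beta=(\psi^P)_m$ and $q=\frac12(p_1-p_3+p_4-p_2)$, its kernel is
$$
J_m'=\mathrm i\,w(q-\mu/2)\big[\beta(p_3+\mu/2)-\beta(p_1-\mu/2)\big]\prod_j\chi(p_j/R).
$$
Setting $\mu=0$ in this formula changes the operator by $\hbar P^{O(1)}$, by (4.2). We may then symmetrize under $(p_1,p_3)\leftrightarrow(p_2,p_4)$. This leaves the operator unchanged and gives the kernel
$$
J_m=\tfrac{\mathrm i}2\,w(q)\big[\beta(p_3)+\beta(p_4)-\beta(p_1)-\beta(p_2)\big]\prod_j\chi(p_j/R).
$$

**Exchange of momenta.** The bracket vanishes when $d=(p_1-p_4,\,p_2-p_3)$ is zero. Thus $J_m=d\cdot\tilde J_m$ with $\|\tilde J_m\|_A\le P^{O(1)}$. Let
$$
\zeta=\chi\Big(\frac{p_1-p_4}\eta\Big)\chi\Big(\frac{p_2-p_3}\eta\Big).
$$
By scaling, $d\,\zeta$ is the Fourier transform of a measure of total variation $C\eta$. So $\|B_\mu[J_m\zeta]\|\le\eta P^{O(1)}$. We choose $\eta\le1/M$ to be a fixed negative power of $P$, so small that these terms sum to $O(1/P)$. For small $\varepsilon$ we have $|\mu|\le\eta/2$.

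**One momentum is isolated.** Suppose that $p_1+p_2=p_3+p_4+\mu$ and $w(q)(1-\zeta)\neq0$.

- Since $\zeta\ne1$, both $|p_1-p_4|$ and $|p_2-p_3|$ are at least $\eta/2$.
- Since $|q|\ge\eta$, both $|p_1-p_3|$ and $|p_2-p_4|$ are at least $\eta/2$.
- Since $2q=(p_1-p_2)-(p_3-p_4)$, one of $|p_1-p_2|$ and $|p_3-p_4|$ is at least $\eta$.

Hence $p_1$ or $p_3$ has distance at least $\eta/2$ from the other three momenta.

In each variable take a smooth partition of unity subordinate to squares of side $\eta/100$. Discard the products that miss the set just described, as they do not contribute. Expand each remaining piece of $J_m(1-\zeta)$ in a Fourier series on the doubled squares. This gives
$$
B_\mu[J_m(1-\zeta)]=\sum_\iota c_\iota(t)B_\iota,\qquad\sum_\iota\|c_\iota\|_{C^1[0,T]}\le P^{O(1)} .
$$
Each $B_\iota$ is independent of time and satisfies the hypotheses of Proposition 4.3 with parameters $3R$ and $\eta/4$. Integration by parts in time bounds the total contribution by $P^{O(1)}\hbar^{1/24}$. We fix $\varepsilon\le1/48$ so small that this is $O(1/P)$ and the earlier smallness conditions hold. ∎

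*Proof of Proposition 4.3.* Passing to $B^*$ if necessary, assume that $\gamma_1$ is isolated. Here $\lesssim$ hides a factor $C(R/\eta)^{A}$ with $A$ absolute. Put $L=\hbar^{-1/12}$.

For $0\le\sigma\le L$, the operator $B(\sigma)=e^{\mathrm i\sigma K}Be^{-\mathrm i\sigma K}$ has the form (4.1) with the wave packets
$$
g_{j\xi}=e^{\mathrm i\sigma\hat p^2/2}g_{jz},\qquad\xi=(z,\sigma).
$$
Write $I_\gamma(y,\sigma)=\int\gamma(p)e^{\mathrm i(p\cdot y+\sigma|p|^2/2)}dp$. For $\gamma=\gamma_j$ or $\gamma=\bar\gamma_j\gamma_l$ and $|\sigma|\le L$, integration by parts gives
$$
|I_\gamma(y,\sigma)|\lesssim(1+|y|/L)^{-4}. \tag{4.3}
$$
By Poisson summation, $|g_{j\xi}(x)|\lesssim N^{1/2}(1+|x-z|/L\hbar)^{-4}$. Consequently
$$
\|g_{j\xi}\|_1+\big\||x-z|\,g_{j\xi}\big\|_2\lesssim L^2\hbar, \tag{4.4}
$$
while $\|g_{j\xi}\|_2\lesssim1$ by unitarity.

**Averaging over the free flow.** Let $d\xi$ be normalized Lebesgue measure on $\mathbb T^2\times[0,L]$, and let $Y_\xi=a^*(g_{2\xi})a(g_{4\xi})a(g_{3\xi})$. Then
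$$
\bar B:=\frac1L\int_0^LB(\sigma)\,d\sigma=\sum_pa_p^*S_p,\qquad S_p=\int e^{\mathrm i\mu\cdot z/\hbar}\langle e_p,g_{1\xi}\rangle\,Y_\xi\,d\xi .
$$
We apply Cauchy–Schwarz and bound $S_p^*S_p$ by the anticommutator $\{S_p^*,S_p\}$. This device for cubic operators is taken from [C, HO]. Since $\sum_pa_p^*a_p=N$,
$$
|\langle\bar B\rangle|^2\le N\sum_p\langle\{S_p^*,S_p\}\rangle\le N\iint|\langle g_{1\xi},g_{1\xi'}\rangle|\;\|\{Y_\xi^*,Y_{\xi'}\}\|\,d\xi\,d\xi' .
$$
Every term in the anticommutator of two cubic monomials contains a contraction. Hence
$$
\|\{Y_\xi^*,Y_{\xi'}\}\|\lesssim\sum_{j,l=2}^4|\langle g_{j\xi},g_{l\xi'}\rangle| .
$$
Choose the representative $z-z'\in[-\frac12,\frac12]^2$. By Poisson summation and (4.3),
$$
\Big|\langle g_{j\xi},g_{l\xi'}\rangle-I_{\bar\gamma_j\gamma_l}\Big(\frac{z-z'}\hbar,\sigma'-\sigma\Big)\Big|\lesssim(L\hbar)^4 .
$$

Let $p\in\operatorname{supp}\gamma_1$ and $p'\in\operatorname{supp}\gamma_j$ with $j\ge2$. The sum $|y+\sigma p|+|y+\sigma p'|$ is at least $\eta|\sigma|$ and at least $|y|-R|\sigma|$. So it is at least $\eta(|y|+|\sigma|)/3R$.

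It follows that for each $(y,\sigma)$, the gradient of the phase is at least $\eta(|y|+|\sigma|)/6R$ throughout one of the two supports. Four integrations by parts in the corresponding integral give
$$
|I_{|\gamma_1|^2}(y,\sigma)\,I_{\bar\gamma_j\gamma_l}(y,\sigma)|\lesssim(1+|y|+|\sigma|)^{-4}\qquad(j,l\ge2).
$$
This is integrable over $\mathbb R^3$. Therefore, in every state,
$$
|\langle\bar B\rangle|^2\lesssim N\hbar^2L^{-1}+N(L\hbar)^4\lesssim L^{-1}. \tag{4.5}
$$

**Comparison with the interacting flow.** We claim that at all times
$$
|\langle[W,B(\sigma)]\rangle|\lesssim L^2\hbar^{1/3}\qquad(0\le\sigma\le L). \tag{4.6}
$$
Let $r=\hbar^{1/3}$. Split $W=W'+W''$ according to $V=V_r+(V-V_r)$, and put $\mathfrak b=a^*(g_{1\xi})Y_\xi$.

Up to a constant, $W'=\frac1{2N}\sum_k\hat V_r(k)\varrho_k\varrho_{-k}$, where $\varrho_k=\sum_ie^{\mathrm ik\cdot x_i}$ has norm at most $N$. Since $\mathfrak b$ preserves the particle number, we may replace $e^{\mathrm ik\cdot x}$ by $e^{\mathrm ik\cdot x}-e^{\mathrm ik\cdot z}$ in $[\varrho_k,\mathfrak b]$. By (4.4), $\|[\varrho_k,\mathfrak b]\|\lesssim|k|L^2\hbar$. Summing over $k$ gives
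$$
\|[W',B(\sigma)]\|\lesssim L^2\hbar r^{-2}.
$$

For $W''$ we use the position-space operators $a_x$:
$$
\langle[W'',\mathfrak b]\rangle=\frac1{2N}\iint(V-V_r)(x-y)\Big(\big\langle a_ya_x\Psi,[a_ya_x,\mathfrak b]\Psi\big\rangle-\big\langle[a_ya_x,\mathfrak b^*]\Psi,a_ya_x\Psi\big\rangle\Big)dx\,dy .
$$
With $G=\sum_j|g_{j\xi}|$, the anticommutation relations give
$$
\|[a_ya_x,\mathfrak b]\Psi\|\lesssim G(x)\|a_y\Psi\|+G(y)\|a_x\Psi\|+G(x)G(y),
$$
and likewise for $\mathfrak b^*$. By translation covariance and (4.4), $\int G(x)\,dz\lesssim L^2\hbar$ and $\int G(x)G(y)\,dz\lesssim1$. Also $\iint u_r(x-y)\|a_ya_x\Psi\|^2\le CrN^2$, by (3.2) and (3.4). Cauchy–Schwarz now yields
$$
|\langle[W'',B(\sigma)]\rangle|\lesssim\frac1N\iint u_r(x-y)\,\|a_ya_x\Psi\|\big(L^2\hbar\|a_y\Psi\|+1\big)\,dx\,dy\lesssim L^2r .
$$
This proves (4.6).

By Duhamel's formula and (4.6),
$$
|\langle B\rangle_{t'+\hbar\sigma}-\langle B(\sigma)\rangle_{t'}|\lesssim L^3\hbar^{1/3}.
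$$
Average over $\sigma\in[0,L]$ and integrate over $t'\in[0,t]$. The shift of the time interval costs at most $2L\hbar\|B\|$. With (4.5),
$$
\Big|\int_0^t\langle B\rangle_{t'}\,dt'\Big|\lesssim L\hbar+L^3\hbar^{1/3}+L^{-1/2}\lesssim\hbar^{1/24}. \qquad ∎
$$

### 4.2 High occupancies

We first express the force through occupation numbers. We then bound their fluctuations by $\mathcal E$.

*Proof of Lemma 4.2.* Fix $y$ in a square $Q'$ and put $u=V_{M\hbar}(\cdot-y)$. Insert the Fourier series of $u$ and use $\beta(\hat p)e^{\mathrm ik\cdot x}=e^{\mathrm ik\cdot x}\beta(\hat p+\hbar k)$. Taylor's formula gives
$$
\frac{\mathrm i}\hbar[u,\Phi]=-\frac{\mathrm i}\hbar\sum_{1\le|\alpha|<n}\frac{(-\mathrm i\hbar\partial)^\alpha u}{\alpha!}\operatorname{Op}(\partial_v^\alpha\psi^P)+R_n .
$$
Only frequencies $|\hbar k|\le2/M$ occur, so $\|R_n\|_1\le C_nNP^4\hbar^{-2}M^{-n}$. This is $O(N/P)$ for a fixed large $n$.

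By (3.1),
$$
\sum_Q\ell^2\sup_Q|\nabla u|\le C\log N,\qquad\sum_Q\ell^2\sup_Q|\partial^\alpha u|\le C_\alpha(M\hbar)^{1-|\alpha|}\quad(|\alpha|\ge2).
$$
Hence the terms with $|\alpha|\ge2$ have trace norm $O(NP^2/M)$, by Lemma 3.2.

The remaining term is $-\sum_Q\nabla u\cdot\mathbf 1_Q\operatorname{Op}(\nabla_v\psi^P)$. Let $\kappa_{QQ'}$ be the mean of $\nabla V_{M\hbar}(x-x')$ over $Q\times Q'$. Replacing $\nabla u$ by $\kappa_{QQ'}$ on each $Q$ costs $O(NP^2\ell/M\hbar)=O(NP^{-6})$. Replacing $\mathbf 1_Q\operatorname{Op}$ by $D_Q$ then costs $O(NP^{-2}\log N)$. So
$$
\Big\|\frac{\mathrm i}\hbar[u,\Phi]+\sum_Q\kappa_{QQ'}\cdot D_Q(\nabla_v\psi^P)\Big\|_1\le CN/P .
$$
By (3.5), $\mathcal G[V_{M\hbar}]$ is within $C/P$ in norm of
$$
-\frac1{N^2}\sum_{i\ne j}\sum_{Q,Q'}\kappa_{QQ'}\cdot D_Q(\nabla_v\psi^P)_i\,\mathbf 1_{Q'}(x_j).
$$
The force is odd, so $\kappa_{QQ}=0$ and the terms $i=j$ may be added. The result is exactly $-\int\hat\jmath\cdot\nabla V_{M\hbar}*\hat\rho$. ∎

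*Proof of Proposition 3.3.* We omit $t$. Let $\omega(y)=-\theta\log(1+e^{-y/\theta})$, with $\omega(y)=\min(y,0)$ if $\theta=0$. Since $hf-\theta\mathsf s(f)=\omega(h)$,
$$
\mathcal E=\frac{\langle H\rangle-\theta S}N+\langle\mathsf m(\psi)\rangle+\frac12\int U\rho-\iint\omega(h). \tag{4.7}
$$
Call a mode $(Q,p)$ *slow* if $|p|\le P$, and let $\sum'$ run over slow modes. In such sums $h$, $f$ and $b$ are evaluated at $(x_Q,p)$. Put $n_Q^>=n_Q-\sum_p'n_{Q,p}$.

**Local Neumann estimate.** Set $e(v)=\frac12|v|^2\chi(v/P)+\frac12P^2(1-\chi(v/P))$. Then
$$
\tfrac12\min(|v|,P)^2\le e(v)\le\min(\tfrac12|v|^2,2P^2).
$$
Neumann bracketing gives $\hat p^2\ge\bigoplus_Qk_Q^2$. The second quantization of $\frac12k_Q^2-e(k_Q)$ is nonnegative and commutes with $n_Q$. By the eigenvalue sum (A.1), it is therefore at least
$$
Z_Q=\Big(\frac{c_0n_Q(n_Q-1)}\nu-2P^2n_Q\Big)_+ .
$$
Apply Lemma 3.2 to $P^{-2}(e-\frac12P^2)$. We obtain
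$$
K\ge\sum_{Q,p}e(p)\,n_{Q,p}+\sum_QZ_Q-CNP^{-2}. \tag{4.8}
$$

**Interaction.** By (3.2) and (3.4), replacing $V$ by $V_{M\hbar}$ in $\langle W\rangle/N$ costs $O(M\hbar)$. Adding the terms $i=j$ costs $O(\hbar)$. Since $\hat V_{M\hbar}\ge0$, the $V_{M\hbar}$-energy of $N^{-1}\sum_i\delta_{x_i}-\rho$ is nonnegative. Hence
$$
\frac{\langle W\rangle}N\ge\frac1N\sum_QU(x_Q)\langle n_Q\rangle-\frac12\int U\rho-\frac CP . \tag{4.9}
$$

**Entropy.** Let $\mathbb P$ be the joint law of the slow occupation numbers, and let $\mathsf H(\mathbb P)$ be its Shannon entropy. Compress the one-particle density matrix to the orthogonal complement of the slow modes, and call its eigenvalues $\lambda_1\ge\lambda_2\ge\dots$. Complete the slow modes to a basis using its eigenvectors.

The entropy $S$ is at most the Shannon entropy of the occupation numbers in this basis. By subadditivity,
$$
S\le\mathsf H(\mathbb P)+\sum_j\mathsf s(\lambda_j).
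$$
We have $\sum_j\lambda_j=\sum_Q\langle n_Q^>\rangle$. The $j$th eigenvalue of $\hat p^2$ is at least $c(j-1)/N$, so the min–max principle and (3.4) give $\sum_jj\lambda_j\le CN^2$. Using (3.3) with $a=P+j/(NP)$, we find
$$
S\le\mathsf H(\mathbb P)+P\sum_Q\langle n_Q^>\rangle+CN/P. \tag{4.10}
$$

**Fast particles.** Insert (4.8)–(4.10) into (4.7), and treat $\psi$ by (3.6) and (3.7). On slow modes $e+U+\psi^P=h+O(1/P)$. On all other modes $e+U+\psi^P-\theta P\ge P^2/4$. A Riemann sum estimate gives $\iint\omega(h)=N^{-1}\sum'\omega(h)+O(1/P)$. Therefore
$$
N\Big(\mathcal E+\frac CP\Big)\ge\mathcal R+\sum_Q\Big\langle\frac{P^2}4n_Q^>+Z_Q\Big\rangle,\qquad\mathcal R={\sum}'\big(h\langle n_{Q,p}\rangle-\omega(h)\big)-\theta\mathsf H(\mathbb P). \tag{4.11}
$$
If $n_Q-1\ge4P^2\nu/c_0$, then $Z_Q\ge c_0n_Q^2/4\nu$. Otherwise $n_Q^>\le CP^2\nu$. In both cases
$$
\tfrac14P^2n_Q^>+Z_Q\ge c\,(n_Q^>)^2/\nu. \tag{4.12}
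$$

**Slow particles.** Let $X_Q=\nu^{-1}\sum_p'b\,(n_{Q,p}-f)$. We claim that
$$
c\,\nu\sum_Q\langle X_Q^2\rangle\le\mathcal R+C\ell^{-2}. \tag{4.13}
$$

*Case $\theta>0$.* Here $\mathcal R/\theta$ is the relative entropy of $\mathbb P$ with respect to the product $\mathbb Q$ of Bernoulli laws with means $f(x_Q,p)$. For real $y$,
$$
\log\mathbb E_{\mathbb Q}e^{y\nu X_Q}={\sum_p}'\Big(\log\big(1+f(e^{yb}-1)\big)-ybf\Big)\le C\nu y^2 .
$$
Indeed, for $|y|\le1$ each term is at most $y^2f$. For $|y|\ge1$ each term is at most $\log(1+e^{|y|}f)+|y|f$. Since $f\le Ce^{-|p|^2/2\theta}$ and the dimension is two, these sum to $O(\nu y^2)$.

Averaging over a centred Gaussian $y$ of variance $2c/\nu$ gives $\mathbb E_{\mathbb Q}e^{c\nu X_Q^2}\le2$ for small $c$. The $X_Q$ are independent under $\mathbb Q$, so the entropy inequality yields (4.13).

*Case $\theta=0$.* Here $\mathcal R=\sum'|h|\,\langle|n_{Q,p}-f|\rangle$. Regularity of the Fermi surface and the quadratic growth of $h$ give $|\{v:|h(x,v)|\le y\}|\le Cy$ for all $y>0$. So at most $C\nu(y+\nu^{-1/2})$ modes of a square satisfy $|h|\le y$. It follows that
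$$
y\nu|X_Q|\le{\sum_p}'|h|\,|n_{Q,p}-f|+C\nu y(y+\nu^{-1/2}).
$$
Taking $y$ to be a small multiple of $|X_Q|$ proves (4.13).

**Conclusion.** For $x\in Q$, a Riemann sum estimate gives $\rho_b(x)=\nu^{-1}\sum_p'bf+O(1/P)$. When $\theta=0$ this uses the area bound above. Hence
$$
|\hat\rho_b-\rho_b|\le|X_Q|+n_Q^>/\nu+C/P\qquad\text{on }Q.
$$
Square, integrate, and use (4.11)–(4.13) together with $\ell^2=\nu/N$. ∎

## Appendix A. Proof of the dyadic bounds

The difference $V_{s/2}-V_s$ is the periodization of $s^{-1}\varphi(x/s)$ for a fixed Schwartz function $\varphi$. Also $V_s=0$ for $s\ge1/\pi$. Summing over $s=2^jr$ with $j\ge1$, and with $j\le0$, gives the two bounds in (3.1).

The proof of (3.2) is the single-scale case of the argument in [S], which rests on the local exclusion principle of Dyson and Lenard [DL]. On a square of side $s$, the $j$th Neumann eigenvalue of $-\Delta$ is at least $c(j-1)/s^2$. Hence $n$ fermions in that square have Neumann kinetic energy at least
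$$
\frac{c_0\,n(n-1)}{Ns^2}. \tag{A.1}
$$
Bracketing gives $\sum_Qn_Q(n_Q-1)\le Cs^2NK$ for every translate of the dyadic grid of side $s\le1$. Two points at distance at most $s/2$ share a square for at least a quarter of all translates. Averaging over translates yields
$$
\sum_{i\ne j}\mathbf 1(|x_i-x_j|\le s)\le Cs^2NK\qquad(s>0),
$$
where for $s>1/2$ we use the grid with a single square. The function $u_r$ is radially decreasing with $\int_{\mathbb R^2}u_r\le Cr$. The layer-cake formula gives (3.2). ∎

## Appendix B. Proof of Lemma 3.2

Let $\beta(v)$ be supported in $|v|\le3P$ with $\|\beta\|_{C^{10}}\le1$, and put $\tilde\chi=\chi(\cdot/3P)$. On $\mathbb R^2$ the operator $\beta(\hat p)$ has a kernel $k_\beta(x-z)$ with $|k_\beta(x)|\le CP^2N(1+|x|/\hbar)^{-10}$. For every square $Q'$ of the planar grid of side $\ell$,
$$
\|\mathbf 1_{Q'}k_\beta(\cdot-z)\|_2\le CP^2N^{1/2}\big(1+\operatorname{dist}(z,Q')/\hbar\big)^{-6}. \tag{B.1}
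$$
The same holds for $\tilde\chi$.

Consider three realizations of $\beta$: the operator $\beta(\hat p)$ on $\mathbb T^2$, the periodic operator $D_Q(\beta)$, and, for radial $\beta$, the Neumann operator $\beta(k_Q)$. In each case the kernel $\beta(x,z)$ is obtained from $k_\beta$ by the method of images. Since $\beta=\beta\tilde\chi$, each operator equals
$$
\int|\beta(\cdot,z)\rangle\langle\tilde\chi(\cdot,z)|\,dz,
$$
with $z$ ranging over $\mathbb T^2$ or over $Q$.

Put $E(z)=CP^2N^{1/2}(1+\operatorname{dist}(z,\partial Q)/\hbar)^{-3}$, and sum (B.1) over the relevant squares. For $z\in Q$, each version of $\beta(\cdot,z)$ differs from $\mathbf 1_Qk_\beta(\cdot-z)$ by at most $E(z)$ in $L^2$. The same is true for $\tilde\chi$. For $z\notin Q$, the torus kernel satisfies $\|\mathbf 1_Q\beta(\cdot,z)\|_2\le E(z)$.

Thus $\mathbf 1_Q\beta(\hat p)$, $D_Q(\beta)$ and $\beta(k_Q)$ differ in trace norm by at most
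$$
CP^2N^{1/2}\int E(z)\,dz\le CP^4N\ell\hbar\le C\nu P^{-4}.
$$

For a general $b$, apply this to the $O(P^2)$ functions $\beta=b_m(\cdot+\hbar m/2)$. Then replace $e^{\mathrm im\cdot x}$ by $e^{\mathrm im\cdot x_Q}$ and remove the shift $\hbar m/2$. These two steps cost $O(P^5\ell\nu)=O(\nu P^{-2})$ in total. The remaining bound follows from $\|D_Q(b)\|_1\le C\nu P^2$. ∎

## Appendix C. Initial states

The Gibbs state, or any ground state if $\theta=0$, minimizes $\mathcal E(0)$. It therefore suffices to give one trial state.

Let $\kappa=1/\lceil N^{1/16}\rceil$ and $\kappa'=\kappa-\kappa^2$. Tile $\mathbb T^2$ by squares $Q$ of side $\kappa$. Choose real $\zeta_Q\in C_c^\infty(Q)$ with $\sum_{n\in\mathbb Z^2}\zeta_Q(\cdot+\kappa'n)^2=1$ on $\mathbb R^2$ and $|\nabla\zeta_Q|\le C\kappa^{-2}$. The functions
$$
\kappa'^{-1}\zeta_Q\,e^{\mathrm ip\cdot x/\hbar},\qquad p\in(2\pi\hbar/\kappa')\mathbb Z^2,
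$$
are orthonormal. In each of them, $\frac12\hat p^2+\operatorname{Op}(\psi_0)$ has expectation $\frac12|p|^2+\psi_0(x_Q,p)+O(\kappa)$.

Cover $\{|v|\le\log N\}$ by phase-space cubes $\Delta$ of side $\kappa$ lying over the squares $Q$. Each contains $d_\Delta=N\kappa^4(1+O(\kappa))$ of these modes. Let $f_\Delta$ be the mean of $f_0$ on $\Delta$. Choose integers $0\le k_\Delta\le d_\Delta$ with
$$
\sum_\Delta k_\Delta=N,\qquad\sum_\Delta|k_\Delta-d_\Delta f_\Delta|\le C\kappa N .
$$
Take the uniform mixture of all Slater determinants with $k_\Delta$ modes in each cube.

The kinetic term and the $\psi_0$ term then equal their classical values up to $O(\kappa\log^2N)$. The function $\mathsf s$ is concave and $\frac12$-Hölder continuous. Hence Stirling's formula gives
$$
\frac SN=\frac1N\sum_\Delta\log\binom{d_\Delta}{k_\Delta}\ge\iint\mathsf s(f_0)-C\kappa^{1/2}\log N .
$$
The numbers $n_Q$ are deterministic, and $\sum_Q|n_Q/N-\int_Q\rho_0|\le C\kappa$. By Lemma 3.1,
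$$
\frac{\langle W\rangle}N=\frac12\int U_0\rho_0+O(r+\kappa r^{-2}).
$$
Choosing $r=\kappa^{1/3}$ gives $\mathcal E(0)\le C\kappa^{1/3}\le CN^{-1/48}$. ∎
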